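\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\Q}{\bar{\mathbf Q}_\ell}
\newcommand{\kk}{\mathbf k}
\newcommand{\II}{\mathbf I}
\newcommand{\cL}{\mathcal L}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\st}[2]{\par\smallskip(#1) \emph{#2}\par\smallskip\noindent}

\title{On Lusztig induction of characteristic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

\subsection*{0.1}
Let $\kk$ be an algebraic closure of $F_p$ and let $\hat G$ be an affine algebraic group over $\kk$ whose identity component $G$ is reductive. We fix a connected component $D$ of $\hat G$ and a Steinberg map $F:\hat G\to\hat G$ (an endomorphism some power of which is a Frobenius map) with $F(D)=D$. Let $cl(D^F)$ be the space of functions $D^F\to\Q$ ($\ell\ne p$) which are invariant under conjugation by $G^F$.

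A \emph{Levi coset} of $D$ is a nonempty set $E$ consisting of all elements of $D$ which normalize a given parabolic subgroup $P$ of $G$ and a given Levi subgroup $M$ of $P$. It is a coset of $M$. Let $\Pi(E)$ be the set of all $P$ which give rise to $E$. Assume that $F(E)=E$, and let $P\in\Pi(E)$ have unipotent radical $U$; we do not require $F(P)=P$. A pair $(g,m)\in D^F\times E^F$ acts on
$$X_U=\{x\in G;\ x^{-1}F(x)\in U\}$$
by $x\mapsto gxm^{-1}$. Let $\gamma_P(g,m)$ be its alternating trace on $H^*_c(X_U,\Q)$. Lusztig induction and restriction (\cite{DL}, \cite{L76}, and \cite{DM1} for $D\neq G$) are given by
$$R_{E,P}^D(f)(g)=\frac1{|M^F|}\sum_{m\in E^F}\gamma_P(g,m)f(m),\qquad
{}^*R_{E,P}^D(f')(m)=\frac1{|G^F|}\sum_{g\in D^F}\gamma_P(g,m)f'(g).$$

Suppose for a moment that $D=G$ and that $F$ is a Frobenius map over $F_q$. In \cite{L21} Lusztig used intersection cohomology to define a map $\mathcal R_M^G:cl(M^F)\to cl(G^F)$. He proved that $\mathcal R_M^G=R_{M,P}^G$ for $q\gg0$ and conjectured this for all $q$. His proof rests on the comparison theorem \cite[1.14, 9.2]{L90} for cuspidal character sheaves. Shoji extended that theorem to all $q$ when $G$ has connected centre; Geck \cite[3.4]{Ge} surveys this and treats the general case as open. Gaitsgory, Rozenblyum and Varshavsky \cite{GRV} proved for all $q$ that $R_{M,P}^G$ is independent of $P$ and is computed by parabolic induction of character sheaves, with a Weil structure coming from intertwining functors. They identify this statement with the conjecture of \cite{L21}. Using \cite{GRV}, Cotner \cite{Co} proved the Mackey formula for all $q$; for $q>2$ it was known from \cite{BM}. All these results concern connected groups with a Frobenius map, and the sheaves involved are character sheaves.

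We remove these three restrictions. In \S1 we attach to every $M$-equivariant perverse sheaf $K$ on $E$ a perverse sheaf $\ind_E^DK$ on $D$. Its definition involves no parabolic subgroup, but it is canonically isomorphic to the parabolic induction of $K$ through any $P\in\Pi(E)$. An isomorphism $\phi:F^*K\to K$ induces an isomorphism $\tilde\phi:F^*\ind_E^DK\to\ind_E^DK$. Our main result, proved in \S3, is the following identity of characteristic functions.
\st{a}{For any $\hat G,D,F,E,P$ and any $K,\phi$ as above,
$$R_{E,P}^D(\chi_{K,\phi})=\chi_{\ind_E^DK,\tilde\phi}.$$}
There is no condition on $p$ or $q$. Suzuki and Ree groups are allowed, and so are components whose order in $\hat G/G$ is divisible by $p$. From (a) we deduce (see 1.7 and 3.5):
\st{b}{$R_{E,P}^D$ is independent of $P$. In the setting of \cite{L21} we have $\mathcal R_M^G=R_{M,P}^G$ for all $q$, and the formula which defines $\mathcal R_M^G$ on admissible local systems holds for all equivariant local systems on all strata.}
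In particular, the comparison theorem of \cite{L90} holds for all $q$ with Lusztig's own Weil structures. In \S4 and \S5 we prove, in the same generality as (a):
\st{c}{Lusztig induction satisfies the Mackey formula and commutes with Shintani descent.}
In view of \cite{GRV}, we claim no priority for (a) in the case of character sheaves on a connected group with a Frobenius map. For general $K$, or for general $D$, we know of no earlier proof of (a), even for large $q$. For earlier work on the Mackey formula for disconnected groups see \cite{DM1}, \cite{DM2}, \cite{Ci}. Commutation with Shintani descent was studied by Digne \cite{Di} in good characteristic.

\subsection*{0.2}
To prove (a) we translate $K$ by a variable element $z$ of a central torus. The two sides agree, one fibre of the adjoint quotient at a time, when $z$ is generic. As functions of $z$ they involve few characters, so over a large field they agree for all $z$. We then return to the given field by congruences modulo large primes. The results of \cite{L90}, \cite{GRV}, \cite{Co} are not used.

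Several ingredients are borrowed. Restriction of scalars with its cyclic automorphism was applied to Lusztig induction in \cite{Di}. Descent along an extension of large prime degree is the method of \cite{Co}, and congruences for characteristic functions appear in \cite{Ge}. For the recovery of characters from their values at regular elements when $q$ is large, see for example \cite{CO}. The use of the Springer map in 2.2 comes from \cite{MV}, and the pairing of a sheaf with the Lang covering in 2.4 is close to \cite{Bo}. For $D=G$, the exactness in 1.4(a) is proved in \cite{BY}. For independence of $P$ for $\mathcal D$-modules on a Lie algebra, compare \cite{Gun}. By a result of Gunningham quoted in \cite{GRV}, this independence fails on the whole equivariant derived category, which is why (a) is stated for perverse sheaves.

\subsection*{0.3}
\emph{Notation.} We write ${}^xA=xAx^{-1}$, $g_s$ for the semisimple part of $g$, and $Z_G(\ )$ for centralizers. Lie algebras are denoted by Gothic letters. Let $W$ be the Weyl group of $G$ and let $w=2|W|$.

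Complexes belong to the bounded constructible derived category of $\Q$-sheaves, or to its equivariant version, and functors are derived. Given $\phi:F^*K\to K$, the value of $\chi_{K,\phi}$ at an $F$-fixed point is the alternating trace of $\phi$ on the stalk. The $r$-th iterate of $\phi$ is $\phi^{(r)}:F^{r*}K\to K$. A representation \emph{occurs in} $H^*_c$ if it occurs in some $H^i_c$.

Let $h$ be an automorphism of finite order of a quasi-projective variety $X$, and let $h'$ be its $p'$-part. We write $\tr(h,X)$ for the alternating trace of $h$ on $H^*_c(X,\Q)$. By \cite[3.2, 3.3]{DL},
\st{a}{$\tr(h,X)$ is an integer, equal to $\tr(h,X^{h'})$.}

\section*{1. The definition of $\ind_E^D$}

\subsection*{1.1}
Let $E,M,P,U$ be as in 0.1 and let $\nu=\dim U$. The group $\hat M$ generated by $E$ has identity component $M$. The identity component $Z$ of the centre of $\hat M$ is a torus.

There is a cocharacter $\lambda$ of $Z$ with positive weights on $\mathfrak u$ and negative weights on $\mathfrak g/\mathfrak p$. Indeed, take such a cocharacter of the centre of $M$ and add up its conjugates under the powers of an element of $E$. Thus all weights of $Z$ on $\mathfrak g/\mathfrak m$ are nontrivial, $M=Z_G(Z)$ and $E=Z_D(Z)$. Conversely, the centralizer in $D$ of a torus of $G$, if nonempty, is a Levi coset: use the parabolic subgroup defined by a generic cocharacter of that torus.

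For $e\in\hat M$ let $\delta(e)=\det(1-\Ad(e),\mathfrak g/\mathfrak m)$. We call $e$ \emph{regular} if $\delta(e)\ne0$. Since $\delta(e)=\delta(e_s)$, this is equivalent to $Z_G(e_s)^0\subset M$. Let $E_{reg}$ be the set of regular elements of $E$.
\st{a}{If $e\in\hat M$ is regular, then $u\mapsto e^{-1}ueu^{-1}$ is an automorphism of the variety $U$.}
Indeed, this map commutes with the action of $\kk^*$ through $\lambda$, which contracts $U$ to $1$, and its differential at $1$ is invertible. By the graded Nakayama lemma it induces a bijection on $\kk[U]$.

\subsection*{1.2}
Let $S=\operatorname{Spec}\kk[E]^M$, where $M$ acts by conjugation. Let $\kappa:E\to S$ be the quotient map and let $E_c=\kappa^{-1}(c)$. The torus $Z$ acts on $E$ by multiplication, hence on $S$. The function $\delta$ descends to $S$; let $S_{reg}$ be the open set where it is nonzero. By factoring $\delta(ze)$ over the weight spaces of $Z$, we obtain:
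\st{a}{For $c\in S$, the set $\{z\in Z;\ zc\notin S_{reg}\}$ is a union of at most $\dim G$ fibres of characters of $Z$, each of which is a weight of $Z$ on $\mathfrak g/\mathfrak m$.}
We shall also need:
\st{b}{$E_c$ is a finite union of $M$-conjugacy classes.}
In a faithful representation of $\hat M$ the characteristic polynomial is constant on $E_c$, so the elements of $E_c$ have bounded order. A reductive group, connected or not, has only finitely many classes of elements of a given order \cite{Gur}. This proves (b).

\subsection*{1.3}
Let $\tilde D_P=\{(g,xP)\in D\times G/P;\ x^{-1}gx\in EU\}$. Writing $x^{-1}gx\in eU$ with $e\in E$, we define $\pi_P:\tilde D_P\to D\times S$ by $(g,xP)\mapsto(g,\kappa(e))$. As $\tilde D_P$ is proper over $D$, the map $\pi_P$ is proper. Its image is affine and proper over $D$, hence finite over $D$.

Let $K$ be an $M$-equivariant complex on $E$. Its inverse image under the smooth map $(g,x)\mapsto e$ descends to a $G$-equivariant complex $\tilde K$ on $\tilde D_P$. The functor $K\mapsto\tilde K[2\nu]$ is exact for the perverse $t$-structures. We set
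$$I_P(K)=\pi_{P!}\tilde K[2\nu].$$
The direct image of $I_P(K)$ on $D$ is the usual parabolic induction of $K$. The functor $I_P$ commutes with Verdier duality, up to a Tate twist. By base change it also commutes with restriction to the part over a closed subset of $S$.

Let $\tilde D_{reg}=\{(g,xM)\in D\times G/M;\ x^{-1}gx\in E_{reg}\}$, an affine variety. By 1.1(a), the map $(u,e)\mapsto ueu^{-1}$ is an isomorphism $U\times E_{reg}\to E_{reg}U$. Hence $\tilde D_{reg}\cong\pi_P^{-1}(D\times S_{reg})$. So the map $\pi:\tilde D_{reg}\to D\times S_{reg}$, $(g,xM)\mapsto(g,\kappa(x^{-1}gx))$, is proper and affine, that is, finite. We conclude:
\st{a}{The restriction of $I_P(K)$ to $D\times S_{reg}$ is $I_{reg}(K):=\pi_*\tilde K[2\nu]$. The functor $I_{reg}$ is $t$-exact and is defined without reference to $P$.}

Define $a:Z\times E\to E$ by $a(z,e)=z^{-1}e$. Apply the construction above to the group $Z\times\hat G$, its component $Z\times D$, the Levi coset $Z\times E$ and the complex $a^*K$. The result is supported on the part of $(Z\times D)\times(Z\times S)$ where the two coordinates in $Z$ agree. We regard it as a complex $\II_P(K)$ on $Z\times D\times S$. Its restriction to $z=1$ is $I_P(K)$.

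\subsection*{1.4}
We show:
\st{a}{The functor $I_P$ is $t$-exact.}
By duality it suffices to show that $K\in{}^pD^{\le0}$ implies $I_P(K)\in{}^pD^{\le0}$.

Assume first that $K$ vanishes outside one fibre $E_c$. Let $N$ be the complex on $\kk^*\times D\times S$ obtained by pulling back $\II_P(K)$ along $\lambda$. It is locally acyclic over $\kk^*$. Indeed, $a^*K$ becomes a constant family after an automorphism of $Z\times E$ over $Z$, and universal local acyclicity is local for the smooth topology on the source and is preserved by proper direct images. For all but finitely many $t$ we have $\lambda(t)c\in S_{reg}$. Hence, by 1.3(a), the geometric generic fibre of $N$ lies in ${}^pD^{\le0}$. By local acyclicity, the fibre $I_P(K)$ at $t=1$ is the complex of nearby cycles. It lies in ${}^pD^{\le0}$ because nearby cycles are right $t$-exact \cite[4.4.2]{BBD}.

In general, $K$ is an iterated extension of complexes $j_!\mathcal E[n]$, where $j:X\to E$ is an irreducible, locally closed, $M$-stable subvariety, $\mathcal E$ is an equivariant local system and $n\ge\dim X$. After refining the strata we may assume that $\kappa(X)$ is locally closed, of dimension $b$ say, and that all fibres of $X\to\kappa(X)$ have dimension $\dim X-b$. We may take $K=j_!\mathcal E[n]$. Then $K|_{E_c}$ lies in ${}^pD^{\le-b}$, and it is zero for $c\notin\kappa(X)$. By the first case the same is true of $I_P(K)|_{D\times\{c\}}$. So the support of $\mathcal H^iI_P(K)$ has dimension at most $b+(-i-b)=-i$. This proves (a).

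\st{b}{If $K$ is perverse and is the intermediate extension of its restriction to $E_{reg}$, then $I_P(K)$ is the intermediate extension of $I_{reg}(K)$.}
A perverse sheaf is the intermediate extension from an open set if and only if it and its dual restrict to objects of ${}^pD^{\le-1}$ on the complement. So (b) follows from (a) and the compatibilities noted in 1.3.

\subsection*{1.5}
From now on $K$ is any $M$-equivariant perverse sheaf on $E$. The map $a$ is smooth and surjective with connected fibres. Hence $a^*K[\dim Z]$ is perverse, and each of its subquotients has the form $a^*K'[\dim Z]$ \cite[4.2.6]{BBD}. By 1.2(a), the support of a nonzero such subquotient meets $Z\times E_{reg}$. Thus 1.4(b) applies to $a^*K[\dim Z]$, even if it does not apply to $K$.

We define a complex $\II(K)$ on $Z\times D\times S$ by requiring that $\II(K)[\dim Z]$ be the intermediate extension of $I_{reg}(a^*K)[\dim Z]$. Let $I(K)$ be its restriction to $z=1$, and let $\ind_E^DK$ be the direct image of $I(K)$ under $D\times S\to D$. By 1.4(b):
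\st{a}{For every $P\in\Pi(E)$ there is a unique isomorphism $\II(K)\cong\II_P(K)$ extending the identification 1.3(a) over $S_{reg}$.}
This isomorphism is $G$-equivariant. It shows that $I(K)\cong I_P(K)$ is perverse, with support finite over $D$. So $\ind_E^DK$ is perverse, and it is canonically isomorphic to the parabolic induction of $K$ through $P$.

\subsection*{1.6}
The map $F$ acts on $E,Z,S,S_{reg},\tilde D_{reg}$ and commutes with $a$ and $\pi$. On each of these varieties some power of $F$ is a Frobenius map, so $F$ is a universal homeomorphism. An isomorphism $\phi:F^*K\to K$ therefore induces a similar isomorphism for $I_{reg}(a^*K)$. By intermediate extension we obtain one for $\II(K)$, and then for $I(K)$ and $\ind_E^DK$. We denote all of these by $\tilde\phi$. They are compatible with the $G$-equivariant structures, and $\phi^{(r)}$ induces $\tilde\phi^{(r)}$.

The stalks of a finite direct image are direct sums over the fibres. Hence, for $g\in D^F$,
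$$\chi_{\ind_E^DK,\tilde\phi}(g)=\sum_{c\in S^F}\chi_{\II(K),\tilde\phi}(1,g,c).\leqno(\mathrm a)$$
For $z\in Z^F$ and $c\in S_{reg}^F$ we find in the same way, using Lang's theorem in $M$,
$$\chi_{\II(K),\tilde\phi}(z,g,c)=\frac1{|M^F|}\sum_{x\in G^F;\ x^{-1}gx\in E_c}\chi_{K,\phi}(z^{-1}x^{-1}gx).\leqno(\mathrm b)$$

\subsection*{1.7}
In this subsection $D=G$, $E=M$ and $F$ is a Frobenius map. We recall the construction in \cite[1.2--1.7]{L21}. Let $Y'$ be an $F$-stable stratum of $M$, and let $\mathcal E$ be an $M$-equivariant local system on $Y'$ with an isomorphism $F^*\mathcal E\to\mathcal E$. The dense open subset of $Y'$ denoted there by $Y'_r$ is $Y'\cap M_{reg}$. (For a Levi subgroup $L\subset M$ and $g\in L$, we have $Z_G(g_s)^0\subset L$ if and only if $Z_M(g_s)^0\subset L$ and $g\in M_{reg}$.) The variety
$$\tilde Y=\{(g,xM);\ x^{-1}gx\in Y'\cap M_{reg}\}$$
is a finite unramified covering of a stratum $Y$ of $G$, and $\dim Y=\dim Y'+2\nu$. Let $\tilde{\mathcal E}$ be the direct image on $Y$ of the local system on $\tilde Y$ defined by $\mathcal E$. Let $\mathcal E^\sharp,\tilde{\mathcal E}^\sharp$ be the intersection cohomology complexes. The map $\mathcal R_M^G$ is defined by sending the characteristic function of $\mathcal E^\sharp$ to that of $\tilde{\mathcal E}^\sharp$ whenever $\mathcal E$ is admissible. For arbitrary $\mathcal E$ we show:
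\st{a}{If $K=\mathcal E^\sharp[\dim Y']$, then $\ind_M^GK\cong\tilde{\mathcal E}^\sharp[\dim Y]$, compatibly with $F$.}
Say that a perverse sheaf has property $(n)$ if its support has dimension $\le n$ and it has no nonzero subobject or quotient with support of dimension $<n$. This property is preserved by intermediate extension. It is also preserved by finite direct images, since the condition on subobjects and quotients means that $\dim\operatorname{supp}\mathcal H^i<-i$ for $i>-n$, both for the sheaf and for its dual.

Now $K$ satisfies the hypothesis of 1.4(b), and $\tilde K[2\nu]$ on $\tilde D_{reg}$ has property $(\dim Y)$. Hence so do $I_{reg}(K)$, $I(K)$ and $\ind_M^GK$. Away from a closed subset of $G$ of dimension $<\dim Y$, only points of $\tilde Y$ contribute to $\ind_M^GK$. There it coincides with $\tilde{\mathcal E}^\sharp[\dim Y]$, compatibly with $F$. By property $(\dim Y)$ this identification extends uniquely to $G$. This proves (a).

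\section*{2. Functions of bounded width}

\subsection*{2.1}
For a torus $T$ let $\mathcal S(T)$ be the group of rank one local systems on $T$ of finite order prime to $p$. If $\cL\in\mathcal S(T)$ is nontrivial, then $H^*_c(T,\cL)=0$. If $T$ is $F$-stable, the Lang map gives a bijection $\theta\mapsto\cL_\theta$ from the characters of $T^F$ to the $F$-stable elements of $\mathcal S(T)$. It is compatible with restriction to $F$-stable subtori, and $\cL_\theta$ has characteristic function $\theta$.

Consider pairs $(T,\cL)$ with $T$ a maximal torus of $G$ and $\cL\in\mathcal S(T)$. A \emph{series} is an equivalence class of such pairs under $G$-conjugation and $\cL\mapsto\cL^{-1}$. For a series $s$ and a torus $Z$ of $G$, let
$$\Xi(Z,s)=\{\cL|_Z;\ (T,\cL)\in s,\ Z\subset T\}.$$
The maximal tori containing $Z$ are conjugate under $Z_G(Z)$, so $|\Xi(Z,s)|\le w$.

Let $T,T'$ denote $F$-stable maximal tori, and $V,V'$ the unipotent radicals of Borel subgroups containing them. The following is \cite[6.2, 7.7]{DL}; for Steinberg maps see \cite[\S11]{DL} or \cite{DM3}.
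\st{a}{Every irreducible representation $\rho$ of $G^F$ occurs in some $H^*_c(X_V)$. If $\rho\boxtimes\theta$ occurs in the $G^F\times T^F$-module $H^*_c(X_V)$ and $\rho^\vee\boxtimes\theta'$ occurs in $H^*_c(X_{V'})$, then $(T,\cL_\theta)$ is $G$-conjugate to $(T',\cL_{\theta'}^{-1})$.}
So all pairs $(T,\cL_\theta)$ attached in this way to $\rho$ lie in one series $s(\rho)$, and $s(\rho)=s(\rho^\vee)$. Including inversion in the definition of a series spares us from distinguishing representations from their duals below. We show:
\st{b}{Suppose that the irreducible representation $\rho\boxtimes\eta$ of $G^F\times M^F$ occurs in $H^*_c(X_U)$. Then $s(\eta)\subset s(\rho)$. If $Z_1$ is an $F$-stable central torus of $M$ and $Z_1^F$ acts on $\eta$ by $\theta$, then $\cL_\theta\in\Xi(Z_1,s(\rho))$.}
Choose $T,V$ in $M$ and $\theta'$ such that $\eta^\vee\boxtimes\theta'$ occurs in $H^*_c(X_V^M)$, where $X_V^M=X_V\cap M$. Multiplication identifies $(X_U\times X_V^M)/M^F$ with $X_{VU}$. By the K\"unneth formula, $\rho\boxtimes\theta'$ occurs in $H^*_c(X_{VU})$. So $(T,\cL_{\theta'})$ belongs to both $s(\eta)$ and $s(\rho)$. The diagonal copy of $Z_1^F$ acts trivially on $X_V^M$, so $\theta'$ restricts to $\theta$. This proves (b).

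\subsection*{2.2}
For $y\in G$ let $X(y)=\{(z,x)\in Z\times G;\ x^{-1}F(x)\in zUy\}$. The group $G^F$ acts on it by left translation on $x$. We show:
\st{a}{If $\rho$ is an irreducible representation of $G^F$ and $\cL\in\mathcal S(Z)$ is not in $\Xi(Z,s(\rho))$, then $\rho$ does not occur in $H^*_c(X(y),\cL)$.}
Let $\mathcal F$ be the $\rho$-isotypic part of the direct image of $\Q$ under $G\to G$, $x\mapsto x^{-1}F(x)$. It is a local system, equivariant for the twisted action $b:y\mapsto byF(b)^{-1}$ of $G$. For a connected unipotent subgroup $V$ normalized by $Z$, consider on $Z\times V\times G$ the tensor product of $\cL$ with the inverse image of $\mathcal F$ under $(z,v,y)\mapsto zvy$. Let $N_V$ be its direct image with compact support under $(z,v,y)\mapsto y$. We must prove that $N_U=0$.

We first prove that $N_V=0$ when $V$ is the unipotent radical of a Borel subgroup $TV$ with $Z\subset T$. Let $A$ be the complex on $G$ defined like $N_V$ but without the factor $Z$. Thus $A_y=R\Gamma_c(Vy,\mathcal F)$, and $(N_V)_y$ is the compactly supported cohomology of $Z\cong Zy$ with coefficients in $\cL\otimes A$. The complex $A$ is equivariant for left translation by $V$ and for the twisted action of $V$, hence for right translation by $F(V)$.

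By the Bruhat decomposition, $y\in VnF(V)$ for some $n$ with ${}^nF(T)=T$. Then $(N_V)_y\cong(N_V)_n$. Write $n=b^{-1}F(b)$. The torus ${}^bT$ is $F$-stable, and the twisted action of $b$ takes $zvn$ to ${}^b(zv)$. After conjugating $Z,\cL,T,V$ by $b$, we may therefore assume that $F(T)=T$ and $n=1$. (In this step $Z$ need not be $F$-stable.) Multiplication identifies $(X_V\times T)/T^F$ with $\{x;\ x^{-1}F(x)\in VT\}$, and the natural map from the latter to $T$ becomes $(x,t)\mapsto t^{-1}F(t)$. Hence the cohomology sheaves of $A|_T$ are direct sums of local systems $\cL'$ with $(T,\cL')\in s(\rho)$. Each $\cL\otimes\cL'|_Z$ is nontrivial, so $(N_V)_1=0$, as required.

Now let $V_M$ be the unipotent radical of any Borel subgroup $B_M$ of $M$. By the case just treated, $R\Gamma_c(V_My,N_U)=(N_{UV_M})_y=0$. So the variety of all pairs $(v,B_M)$ with $v\in V_M$ has no compactly supported cohomology with coefficients in the inverse image of $N_U$ under $(v,B_M)\mapsto vy$. This variety is smooth. The Springer map $(v,B_M)\mapsto v$ is proper and semismall, and its fibre over $1$ has half the dimension of the source. By the decomposition theorem, the direct image of $\Q$ has a shift of the skyscraper sheaf at $1$ as a direct summand. The projection formula now gives $(N_U)_y=0$. This proves (a).

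\subsection*{2.3}
Let $Z_0$ be a finite abelian group and let $C$ be a finite set with an action of a finite group $H$. A function $\varphi:Z_0\times C\to\Q$ is the sum of its isotypic components $\varphi_{\theta,\rho}$ under $Z_0\times H$. We say that $\varphi$ has \emph{width} $\le n$ if for each irreducible $\rho$ there are at most $n$ characters $\theta$ with $\varphi_{\theta,\rho}\ne0$. When $C=D^F$ we always let $H=G^F$ act by left translation.
\st{a}{If $\varphi\ne0$ has width $\le n$ and vanishes outside $Z_1\times C$ for a subset $Z_1\subset Z_0$, then $n|Z_1|\ge|Z_0|$.}
This is the uncertainty inequality of \cite{DS}; we recall the proof. Take a nonzero $H$-isotypic component of $\varphi$ and evaluate it at a suitable point of $C$. We obtain a nonzero function on $Z_0$, supported in $Z_1$, whose translates span a space of dimension $\le n$. Choose a basis of this space consisting of translates. The supports of its members must cover $Z_0$, and (a) follows.

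\st{b}{Given $n$, the following holds for all large $r$ and all $c\in S$. If a function $\varphi$ on $Z^{F^r}\times C$ has width $\le n$ and $\varphi(z,\cdot)=0$ whenever $zc\in S_{reg}$, then $\varphi=0$.}
By (a) and 1.2(a), it suffices to show that $n_r=|\alpha(Z^{F^r})|$ tends to infinity for each nontrivial character $\alpha$ of the torus $Z$. We use additive notation. Since $n_r\alpha$ is trivial on the kernel of the Lang map, it equals $(F^r-1)\beta_r$ for a nonzero $\beta_r$ in the character lattice. Some power of $F$ acts on this lattice as a scalar $>1$, so $\beta_r/n_r=(F^r-1)^{-1}\alpha$ tends to $0$. Hence $n_r\to\infty$.

\subsection*{2.4}
Let $K,\phi$ be as in 1.6 and let $c\in S^F$. We show:
\st{a}{For all large $r$, the function $\varphi(z,g)=\chi_{\II(K),\tilde\phi^{(r)}}(z,g,zc)$ on $Z^{F^r}\times D^{F^r}$ has width $\le w$.}
We use the following case of \cite[Theorem 2.3.2]{V}. Let $\Psi$ be a finite endomorphism of a variety $X$, commuting with a Frobenius map $F_0$. There is $n_0$ such that for $\Phi=\Psi F_0^n$ with $n\ge n_0$, for every complex $A$ and every $u:\Phi^*A\to A$, the alternating trace of $u$ on $H^*_c(X,A)$ is the sum of its alternating traces on the stalks at the points of $X^\Phi$.

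Choose $\sigma\in D^F$, and let $F^d$ be a Frobenius map. Treating each residue class of $r$ modulo $d$ separately, we see that for large $r$ this trace formula holds for the map
$$\Phi:Z\times G\to Z\times G,\qquad\Phi(z,x)=(F^r(z),\sigma^{-1}F^r(x)\sigma).$$
We fix such an $r$. For the rest of the proof we write $F,\tilde\phi$ for $F^r,\tilde\phi^{(r)}$.

Let $J$ be the inverse image of $\II(K)$ under $(z,g)\mapsto(z,g,zc)$. It is a $G$-equivariant complex on $Z\times D$ with characteristic function $\varphi$. Define $\mu:G\to D$ by $\mu(x)=F(x)\sigma x^{-1}$. This map is surjective by Lang's theorem, and $\mu(hx)={}^h\mu(x)$ for $h\in G^F$. For a character $\theta$ of $Z^F$ let
$$A_\theta=\cL_\theta\otimes(1\times\mu)^*J,\qquad H_\theta=H^*_c(Z\times G,A_\theta).$$
The group $G^F$ acts on $H_\theta$ through left translation on $G$. We claim:
\st{b}{If $\rho$ occurs in $H_\theta$, then $\cL_\theta\in\Xi(Z,s(\rho))$.}
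By 1.5(a) and base change, $H_\theta$ is the compactly supported cohomology of
$$\{(z,x,x'P)\in Z\times G\times G/P;\ x'^{-1}\mu(x)x'\in zeU\text{ for some }e\in E_c\}$$
with coefficients in the tensor product of $\cL_\theta$ and the complex given by $K[2\nu]$ in the variable $e$. The map $(z,x,x'P)\mapsto x^{-1}x'P$ is $G^F$-invariant. On its fibre over $bP$ we take $x'=xb$; then $e$ is a well defined $G^F$-invariant map from this fibre to $E_c$. When $e$ is also fixed, the condition on $(z,x')$ reads
$$x'^{-1}F(x')\in zUy,\qquad y=eb^{-1}\sigma^{-1}F(b)\in G.$$
We thus obtain $X(y)$, with coefficients in $\cL_\theta$ tensored with a constant complex on which $G^F$ acts trivially. Now (b) follows from 2.2(a) and the Leray spectral sequences of the two maps.

Next we relate $H_\theta$ to $\varphi$. For $g\in D^F$ define
$$\Phi_g:Z\times G\to Z\times G,\qquad\Phi_g(z,x)=(F(z),g^{-1}F(x)\sigma).$$
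Its fixed points are the $(z,x)$ with $z\in Z^F$ and $\mu(x)=g$. Left translation by any $x_0\in\mu^{-1}(g)$ conjugates $\Phi$ to $\Phi_g$. So the trace formula holds for $\Phi_g$, and $n_1=|\mu^{-1}(g)|$ is a positive integer independent of $g$.

Put $k_g(x)=g^{-1}F(\mu(x))$, an element of $G$. Then
$$\mu(g^{-1}F(x)\sigma)=g^{-1}F(\mu(x))g=k_g(x)\,F(\mu(x))\,k_g(x)^{-1}.$$
The equivariance of $J$, applied to $k_g(x)$, therefore identifies $\Phi_g^*(1\times\mu)^*J$ with $(1\times\mu)^*F^*J$. Composing with $\tilde\phi$ and with $F^*\cL_\theta\to\cL_\theta$, we obtain $u_g:\Phi_g^*A_\theta\to A_\theta$. At a fixed point of $\Phi_g$ we have $k_g(x)=1$. So the trace formula gives
$$\sum_i(-1)^i\tr(u_g,H^i_\theta)=n_1\sum_{z\in Z^F}\theta(z)\varphi(z,g).\leqno(\mathrm c)$$

For $h\in G^F$ we have $\Phi_g(z,hx)=\Phi_{h^{-1}g}(z,x)$ and $k_g(hx)h=k_{h^{-1}g}(x)$. Hence $u_{h^{-1}g}=h^*\circ u_g$ on $H_\theta$. It follows that the right side of (c), evaluated at $h^{-1}g$ and viewed as a function of $h$, is a linear combination of matrix coefficients of $H_\theta$. By (b), its $\rho$-isotypic component vanishes unless $\cL_\theta\in\Xi(Z,s(\rho))$. This proves (a).

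\section*{3. Proof of 0.1(a)}

\subsection*{3.1}
We show:
\st{a}{If $g\in D^F$ and $m\in E_{reg}^F$, then $\gamma_P(g,m)=|\{x\in G^F;\ x^{-1}gx=m\}|$.}
Let $x\in X_U$ be fixed by $(g_s,m_s)$. Then $x^{-1}g_sx=m_s=F(x)^{-1}g_sF(x)$, so $x^{-1}F(x)\in U$ commutes with $m_s$. By 1.1(a), $x^{-1}F(x)=1$. Thus the fixed point set of $(g_s,m_s)$ is the finite set $\{x\in G^F;\ x^{-1}g_sx=m_s\}$, and (a) follows from 0.3(a).

\subsection*{3.2}
For $r\ge1$ consider $\hat G^r$ with the Steinberg map
$$F_r(x_1,\dots,x_r)=(F(x_r),F(x_1),\dots,F(x_{r-1})).$$
The first projection identifies $(\hat G^r)^{F_r}$ with $\hat G^{F^r}$, and likewise for $D,E,M,Z$. The cyclic shift $\tau(x_1,\dots,x_r)=(x_2,\dots,x_r,x_1)$ commutes with $F_r$ and acts on $\hat G^{F^r}$ as $F$.

Let $\gamma_r$ be the function on $D^{F^r}\times E^{F^r}$ attached as in 0.1 to $(\hat G^r,D^r,F_r,E^r,P^r)$. The parabolic subgroup $P^r$ is stable under $\tau$, whether or not $P$ is stable under $F$. So $\tau$ acts on $X_{U^r}$, and its fixed point set is $X_U$.
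\st{a}{We have $\gamma_r(F(g),F(m))=\gamma_r(g,m)$. If $r$ is a prime not dividing $p|\hat G^F|$ and $(g,m)\in D^F\times E^F$, then $\gamma_r(g,m)\equiv\gamma_P(g,m)\pmod r$.}
The first assertion follows by conjugating with $\tau$. For the second, note that $h=(g,m)$ commutes with $\tau$ and has order prime to $r$. If $h'$ is the $p'$-part of $h$, then the $p'$-part of $h\tau$ is $h'\tau$, whose fixed point set is $X_U^{h'}$. By 0.3(a),
$$\tr(h\tau,X_{U^r})=\tr(h,X_U^{h'})=\gamma_P(g,m).$$
The eigenvalues of $\tau$ are $r$-th roots of unity. So the integers $\tr(h\tau,X_{U^r})$ and $\tr(h,X_{U^r})$ are congruent modulo $r$. This proves (a).

\st{b}{For any series $s$ of $G^r$, at most $w$ elements of $\Xi(Z^r,s)$ are $F_r$-stable. For $m\in E^{F^r}$, the function $(z,g)\mapsto\gamma_r(g,zm)$ on $Z^{F^r}\times D^{F^r}$ has width $\le w$.}
Here $w=2|W|$ refers to $G$, so it does not depend on $r$. An $F_r$-stable element of $\mathcal S(Z^r)$ is determined by its first component, and the first components of the elements of $\Xi(Z^r,s)$ take at most $w$ values. This gives the first assertion. For fixed $g$, the function $(z,h)\mapsto\gamma_r(hg,zm)$ is a linear combination of matrix coefficients of the $Z^{F^r}\times G^{F^r}$-module $H^*_c(X_{U^r})$. So the second assertion follows from the first and from 2.1(b) for $(G^r,F_r)$.

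\subsection*{3.3}
Let $c\in S^F$. We show that for all large $r$, all $z\in Z^{F^r}$ and all $g\in D^{F^r}$,
$$|M^{F^r}|\,\chi_{\II(K),\tilde\phi^{(r)}}(z,g,zc)=\sum_{m\in E_c^{F^r}}\gamma_r(g,zm)\chi_{K,\phi^{(r)}}(m).\leqno(\mathrm a)$$
If $zc\in S_{reg}$, this follows from 1.6(b) for $F^r$ and from 3.1(a) for $(\hat G^r,F_r)$. By 2.4(a) and 3.2(b), the difference of the two sides has width $\le2w$. By 2.3(b) it vanishes when $r$ is large.

\subsection*{3.4}
Fix $g\in D^F$ and $c\in S^F$, and put
$$\alpha=|M^F|\,\chi_{\II(K),\tilde\phi}(1,g,c),\qquad\beta=\sum_{m\in E_c^F}\gamma_P(g,m)\chi_{K,\phi}(m).$$
By 1.6(a), the statement 0.1(a) will follow by summing over $c$ once we show that $\alpha=\beta$.

Suppose that $\alpha\ne\beta$. Choose bases in the cohomology of the stalk of $\II(K)$ at $(1,g,c)$, and of the stalks of $K$ at the points $m_0\in E_c^F$. Let $\mathcal O\subset\Q$ be the ring generated by $(\alpha-\beta)^{-1}$ and by the matrix entries of $\tilde\phi$, of $\phi$, and of the elements of the finite groups $Z_M(m_0)/Z_M(m_0)^0$ on these spaces. It is a finitely generated domain of characteristic $0$. Hence it admits a homomorphism to $\bar F_r$ for every large prime $r$.

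Take such a prime $r$, large enough for 3.2(a) and 3.3(a), and larger than the number of $M$-classes in $E_c$ (see 1.2(b)). Every $F^r$-stable class in $E_c$ is then $F$-stable, so it meets $E_c^F$. Thus each $m\in E_c^{F^r}$ has the form ${}^hm_0$ with $h\in M$ and $m_0\in E_c^F$. By equivariance, the action of $\phi^{(r)}$ at $m$ is conjugate to the product of the $r$-th power of $\phi$ at $m_0$ with the action of $F^r(h)^{-1}h\in Z_M(m_0)$. In particular $\chi_{K,\phi^{(r)}}(m)\in\mathcal O$.

So 3.3(a) with $z=1$ is an identity in $\mathcal O$, and we can map it to $\bar F_r$. The summands on its right side are invariant under $m\mapsto F(m)$. Orbits of length $r$ contribute $0$, so only the $m\in E_c^F$ remain. For the same reason $|M^{F^r}|\equiv|M^F|\pmod r$. Finally, $\tr(B^r)=\tr(B)^r$ for any square matrix $B$ over $\bar F_r$. Using 3.2(a), we obtain in $\bar F_r$
$$\alpha^r=\sum_{m\in E_c^F}\gamma_P(g,m)\chi_{K,\phi}(m)^r=\beta^r.$$
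Thus the unit $\alpha-\beta$ of $\mathcal O$ maps to $0$, a contradiction. This completes the proof of 0.1(a).

\subsection*{3.5}
The functions $\chi_{K,\phi}$ span $cl(E^F)$. Indeed, the $F$-stable irreducible equivariant local systems on the $F$-stable $M$-classes give a basis, and passing to their intersection cohomology complexes is a triangular change of basis. The right side of 0.1(a) does not involve $P$. So $R_{E,P}^D$, and with it $\gamma_P$ and ${}^*R_{E,P}^D$, is independent of $P$. We now write $R_E^D$ and ${}^*R_E^D$.

In the setting of 1.7, the difference $\dim Y-\dim Y'$ is even. By 0.1(a) and 1.7(a), the map $R_M^G$ takes the characteristic function of $\mathcal E^\sharp$ to that of $\tilde{\mathcal E}^\sharp$, for every $\mathcal E$ and every $q$. This proves 0.1(b). When $Y'$ is an isolated stratum and $\mathcal E$ is cuspidal, this is the comparison theorem of \cite{L90}. Its restriction to unipotent elements identifies the two kinds of generalized Green functions.

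\section*{4. The Mackey formula}

\subsection*{4.1}
Let $E'$ be a second $F$-stable Levi coset of $D$. Let $M',P',U',Z'$ be related to $E'$ as $M,P,U,Z$ are to $E$. Let $\Sigma$ be the set of $x\in G$ such that $Z'$ commutes with ${}^xZ$ and $E(x):=E'\cap{}^xE$ is nonempty. It is an $F$-stable union of $(M',M)$-double cosets. When $D=G$, it consists of the $x$ such that $M'\cap{}^xM$ contains a maximal torus of $G$.

For $x\in\Sigma$, the set $E(x)$ is the centralizer of ${}^xZ$ in $E'$, and also the centralizer of $Z'$ in ${}^xE$. By 1.1 it is a Levi coset of $E'$ and of ${}^xE$. As associated parabolic subgroups we take $P(x)=M'\cap{}^xP$ and $P'(x)=P'\cap{}^xM$.

\medskip\noindent\textbf{Theorem 4.2.} \emph{As maps $cl(E^F)\to cl(E'^F)$, we have}
$${}^*R_{E'}^D\circ R_E^D=\sum_{x\in M'^F\backslash\Sigma^F/M^F}R_{E(x)}^{E'}\circ{}^*R_{E(x)}^{{}^xE}\circ\Ad(x).$$

The proof, given in 4.3--4.5, works with the parabolic subgroups just specified and uses no perverse sheaves. For $m\in E^F$ and $m'\in E'^F$ put
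$$\Lambda(m,m')=\sum_{g\in D^F}\gamma_P(g,m)\gamma_{P'}(g,m'),$$
$$\Lambda'(m,m')=\sum_{x\in\Sigma^F}\ \sum_{n\in E(x)^F}\gamma_{P'(x)}({}^xm,n)\gamma_{P(x)}(m',n).$$
The double coset of $x$ has $|M'^F||M^F|/|(M'\cap{}^xM)^F|$ elements. So the theorem is equivalent to the vanishing of the integer-valued function
$$\Delta=|M^F||M'^F|\Lambda-|G^F|\Lambda'.$$

\subsection*{4.3}
We show:
\st{a}{$\Delta(m,m')=0$ if $m\in E_{reg}^F$.}
By 3.1(a), $\Lambda(m,m')=|G^F|\gamma_{P'}(m,m')$.

Suppose that $\gamma_{P'(x)}({}^xm,n)\ne0$. By 0.3(a), $n_s$ is conjugate to ${}^xm_s$ under ${}^xM$. Hence $Z_G(n_s)^0\subset{}^xM$, and $n$ is regular for the Levi coset $E(x)$ of $E'$. By 3.1(a), $\gamma_{P(x)}(m',n)$ is then the number of $y\in M'^F$ with ${}^yn=m'$. Replacing $x$ by $yx$, we find
$$\Lambda'(m,m')=|M'^F|\sum_{x\in\Omega}\gamma_{P'(x)}({}^xm,m'),\qquad\Omega=\{x\in G^F;\ x^{-1}m'x\in E_{reg}\}.$$
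Here $\Omega\subset\Sigma$, since $x\in\Omega$ implies $Z'\subset Z_G(m'_s)^0\subset{}^xM$. It remains to prove that
$$\gamma_{P'}(m,m')=\sum_{x\in\Omega/M^F}\gamma_{P'(x)}({}^xm,m').\leqno(\mathrm b)$$

By 0.3(a), the left side is the trace of $(m,m')$ on
$$X'=\{y\in X_{U'};\ y^{-1}m_sy=m'_s\}.$$
For $y\in X'$ we have $y^{-1}F(y)\in Z_{U'}(m'_s)$. This group is connected, being contracted to $1$ by a cocharacter of $Z'$. So it lies in $Z_G(m'_s)^0=y^{-1}Z_G(m_s)^0y\subset y^{-1}My$. Thus the coset $My$ is $F$-stable. It follows that $X'$ is the disjoint union of the closed subsets $X'\cap Mx^{-1}$, $x\in G^F/M^F$.

These subsets are permuted by $(m,m')$. A nonempty one is stable exactly when $x^{-1}m'x\in E$. In that case $x\in\Omega$, because $x^{-1}m'_sx$ is $M$-conjugate to $m_s$. For $x\in\Omega$, the map $y\mapsto xy$ identifies $X'\cap Mx^{-1}$ with the fixed point set of $({}^xm_s,m'_s)$ on the variety which defines $\gamma_{P'(x)}$. It carries the action of $(m,m')$ to that of $({}^xm,m')$. Another application of 0.3(a) proves (b), and hence (a).

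\subsection*{4.4}
Fix $m\in E^F$. We regard $\varphi(z,m')=\Delta(zm,m')$ as a function on $Z^F\times E'^F$, with $M'^F$ acting by left translation on $E'^F$. Let $\eta$ be an irreducible representation of $M'^F$, and let $s$ be the series of $G$ which contains $s(\eta)$. We show:
\st{a}{If $\varphi_{\theta,\eta}\ne0$, then $\cL_\theta\in\Xi(Z,s)$.}
Suppose first that $\Lambda(zm,m')$ has a nonzero $(\theta,\eta)$-component. By Schur orthogonality in the variable $g$, there is an irreducible $\rho$ such that $\gamma_P(g,zm)$ has a nonzero $(\theta,\rho)$-component and $\gamma_{P'}(g,m')$ has a nonzero $(\rho^\vee,\eta)$-component. By 2.1(b), $\cL_\theta\in\Xi(Z,s(\rho))$ and $s(\rho)=s$.

For $\Lambda'$, we use that ${}^xZ$ centralizes ${}^xE$ to write
$$\Lambda'(zm,m')=\sum_{x,n}\gamma_{P'(x)}({}^xm,n)\gamma_{P(x)}(m',{}^xz\cdot n).$$
If this has a nonzero $(\theta,\eta)$-component, then so does $\gamma_{P(x)}(m',{}^xz\cdot n)$ for some $x,n$. By 2.1(b), applied in $M'$ with the torus ${}^xZ$, we have ${}^x\cL_\theta\in\Xi({}^xZ,s(\eta))$. Hence $\cL_\theta\in\Xi(Z,s)$. This proves (a).

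\subsection*{4.5}
Let $\Delta_r$ be the function $\Delta$ for $(\hat G^r,F_r)$, formed with $E^r,P^r,E'^r,P'^r$. Let $m\in E^F$. By 4.4(a) and 3.2(b), the function $(z,m')\mapsto\Delta_r(zm,m')$ on $Z^{F^r}\times E'^{F^r}$ has width $\le w$. By 4.3(a) it vanishes when $zm$ is regular. By 2.3(b) it is zero for large $r$.

Now let $m'\in E'^F$ and let $r$ be a large prime. The summands in the definition of $\Delta_r(m,m')$ are constant on the orbits of $\tau$. Modulo $r$, only those indexed by $F$-fixed $g$ or $(x,n)$ remain. By 3.2(a) these are congruent to the corresponding summands of $\Delta(m,m')$. The group orders which occur are congruent as well. Thus $\Delta(m,m')$ is divisible by all large primes, so it is zero. Theorem 4.2 is proved.

\section*{5. Shintani descent}

\subsection*{5.1}
Let $\sigma\in E^F$ and let $F'=\Ad(\sigma^{-1})\circ F$. This is a Steinberg map preserving $D$ and $E$. For $g\in D^F$ choose $x\in G$ with $F(x)\sigma=gx$. Then $x^{-1}gx$ lies in $D^{F'}$, and its $G^{F'}$-class depends only on the $G^F$-class of $g$. We define
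$$Sh:cl(D^{F'})\to cl(D^F),\qquad Sh(f)(g)=f(x^{-1}gx),$$
and similarly $Sh:cl(E^{F'})\to cl(E^F)$.

For $D=G$ and $\sigma=1$ this is the twisting operator. For the group $G^r\rtimes\langle\tau\rangle$ with the map $F_r$ of 3.2 and $\sigma=\tau^{-1}$, it is Shintani's correspondence between $F^r$ and $F$, expressed by restriction of scalars as in \cite{Di}. Let $R'{}_E^D$ denote Lusztig induction with respect to $F'$.

\medskip\noindent\textbf{Theorem 5.2.} \emph{We have $Sh\circ R'{}_E^D=R_E^D\circ Sh$.}
\medskip

For $g\in D$ put $k(g)=\sigma^{-1}F(g)\in G$. Then $F'(g)=k(g)F(g)k(g)^{-1}$. For a $G$-equivariant perverse sheaf $A$ on $D$, the action of $k(g)$ therefore identifies $F'^*A$ with $F^*A$. This gives a bijection $\phi\mapsto\phi'$ from isomorphisms $F^*A\to A$ to isomorphisms $F'^*A\to A$.

For $g,x$ as in 5.1 we have $k(x^{-1}gx)=x^{-1}F(x)$. Hence the action of $x$, from the stalk at $x^{-1}gx$ to the stalk at $g$, intertwines $\phi'$ with $\phi$. Thus
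$$Sh(\chi_{A,\phi'})=\chi_{A,\phi}.\leqno(\mathrm a)$$
The same holds on $E$. For $K,\phi$ as in 1.6 we show:
\st{b}{The isomorphism $F'^*\ind_E^DK\to\ind_E^DK$ induced by $\phi'$ is $(\tilde\phi)'$.}
The maps $F$ and $F'$ agree on $Z$ and on $S$. So the operation $\phi\mapsto\phi'$ also makes sense for $\II(K)$, and it suffices to prove the assertion for $\II(K)$. By intermediate extension we may work over $S_{reg}$, that is, on $Z\times\tilde D_{reg}$. Let $(g,xM)\in\tilde D_{reg}$ and $e=x^{-1}gx$. Then $k(g)F(x)=F'(x)k(e)$. So the identification given by $k(g)$ is the one given by the action of $k(e)\in M$ on the stalk of $K$ at $F(z^{-1}e)$.

The isomorphism $\phi'$ uses $k(z^{-1}e)=k(e)F(z)^{-1}$ instead of $k(e)$. The connected group $Z$ acts trivially on $E$ by conjugation, hence trivially on the perverse sheaf $K$. So the two identifications agree, and (b) follows.

Using (a), (b), and 0.1(a) for $F'$ and for $F$, we obtain
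$$Sh\,R'{}_E^D(\chi_{K,\phi'})=Sh(\chi_{\ind_E^DK,(\tilde\phi)'})=\chi_{\ind_E^DK,\tilde\phi}=R_E^D(\chi_{K,\phi})=R_E^D\,Sh(\chi_{K,\phi'}).$$
By 3.5 the functions $\chi_{K,\phi'}$ span $cl(E^{F'})$. This proves Theorem 5.2 and completes the proof of 0.1(c).

\end{document}
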